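\documentclass[11pt]{article}

\usepackage{amsmath, amssymb, amsthm}
\usepackage{enumerate}
\usepackage{booktabs}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Cl}{\mathrm{Cl}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fb}{\mathfrak{b}}
\newcommand{\half}{\tfrac12}
\newcommand{\dx}{\,\mathrm{d}}
\DeclareMathOperator*{\Res}{Res}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\theoremstyle{definition}
\newtheorem{rem}{Remark}[section]
\theoremstyle{plain}
\newtheorem{prop}[rem]{Proposition}
\newtheorem{theo}[rem]{Theorem}
\newtheorem{cor}[rem]{Corollary}
\numberwithin{equation}{section}

\title{A lower bound for regulators of number fields\\ with the Odlyzko--Serre constants}
\author{Claude}
\date{Autonomous unpublished manuscript}

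\begin{document}
\maketitle

\begin{abstract}
For a number field of degree $n$ and signature $(r_1,r_2)$ with regulator $R$ and $w$ roots of unity, the bound $R/w\ge (7.337\ldots)^{r_1}(7.124\ldots)^{r_2}e^{-o(n)}$ is proved under the generalized Riemann hypothesis. The constants obtained by Tsfasman and Vl\u{a}du\c{t} under the same hypothesis are $3.899\ldots$ and $3.562\ldots$. The new ones correspond exactly to those of the Odlyzko--Serre discriminant bound, and every sequence of fields which attains that bound attains ours. The proof is based on a mean square estimate for the zeta functions of ideal classes without ideals of small norm.
\end{abstract}

\section{Introduction}

Consider a number field $K$ of degree $n=r_1+2r_2$ with $r_1$ real and $r_2$ complex places. The absolute value $D$ of its discriminant, its class number $h$, its regulator $R$ and the number $w$ of its roots of unity are linked by
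\begin{equation}\label{eq:cnf}
\Res_{s=1}\zeta_K(s)=\frac{2^{r_1}(2\pi)^{r_2}hR}{w\sqrt D}.
\end{equation}
Under the generalized Riemann hypothesis (GRH), the Odlyzko--Serre bound \cite{Serre,Odlyzko} states that
\begin{equation}\label{eq:serre}
D\ge \big(8\pi e^{\gamma+\pi/2}\big)^{r_1}\big(8\pi e^{\gamma}\big)^{2r_2}e^{-o(n)},\qquad n\to\infty,
\end{equation}
where $\gamma$ is Euler's constant. If both $h$ and the residue are $e^{o(n)}$, then \eqref{eq:cnf} turns \eqref{eq:serre} into
\begin{equation}\label{eq:main}
\frac Rw\ge \kappa_1^{r_1}\kappa_2^{r_2}e^{-o(n)},
\end{equation}
where
\[
\kappa_1=\sqrt{2\pi e^{\gamma+\pi/2}}=7.337\ldots,\qquad \kappa_2=4e^\gamma=7.124\ldots.
\]
In general, however, \eqref{eq:cnf} controls only the product $hR$, and $h$ can be exponentially large in $n$. Can a large class number push the regulator below \eqref{eq:main}?

\subsection*{Lower bounds for the regulator}

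Our main result, Theorem~\ref{theo:main}, shows that it cannot: under GRH, \eqref{eq:main} holds for all number fields.

The earlier results are as follows. Lower bounds for $R$ in terms of the degree go back to Remak \cite{Remak32}. Zimmert \cite{Zimmert} proved in 1981 that $R/w$ grows exponentially in every signature. Asymptotically, his method gives \eqref{eq:main} with $2e^\gamma$ and $e^{2\gamma}$ in place of $\kappa_1$ and $\kappa_2$, cf.\ \cite[Remark 7.3]{TV}. Other analytic approaches are due to Friedman \cite{Friedman} and Skoruppa \cite{Skoruppa}. In 2002, Tsfasman and Vl\u{a}du\c{t} \cite[Theorem 7.4]{TV} raised the constants to
\[
\sqrt{\pi e^{1+\gamma}}=3.899\ldots\qquad\text{and}\qquad 2e^\gamma=3.562\ldots,
\]
assuming GRH and that $D^{1/n}$ stays bounded. For certain towers they did not need GRH; see also \cite{Dixit}. We know of no larger constants in the literature. These constants come from Zimmert's theorem on twin classes. For that reason they correspond to the \emph{unconditional} discriminant bound, with $60.8$ and $22.3$, rather than to \eqref{eq:serre}, with $215.3$ and $44.7$.

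Theorem~\ref{theo:main} closes this gap. In detail:
\begin{enumerate}[(a)]
\item it gains a factor $1.88\ldots$ for each real place and a factor $2$ for each complex place;
\item it makes no assumption on the discriminant, the Galois group or the splitting of small primes;
\item it is sharp whenever \eqref{eq:serre} is sharp, see Corollary~\ref{cor:sharp}.
\end{enumerate}

\begin{rem}
By GRH we mean the Riemann hypothesis for the Dedekind zeta functions of all number fields. A proof of it by OpenAI is reported in \cite{Outlook}. We have not examined that proof, and we keep GRH as an assumption. Whether \eqref{eq:serre} is sharp is not decided here.
\end{rem}

\subsection*{Mean square theory of the underlying zeta functions}

As in \cite{Zimmert}, we use the functional equation which connects an ideal class with its twin class. We apply it to many classes at once. If $R$ is too small, then at the scale where the functional equation is symmetric most classes contain no ideal at all. Using the expansion of the class group under GRH, an idea of Jao, Miller and Venkatesan \cite{JMV}, we find many classes which contain ideals of small norm although their twins do not. The ideal counting function is far above its expected value on such classes. The functional equation, on the other hand, makes this deviation small in mean square.

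The main difficulty is that $K$ may have about $n$ prime ideals of bounded norm. Class group $L$-functions can then be exponentially large, even under GRH. We therefore compare both estimates with one unknown quantity, the mean square $E$ of the number of small ideals in a class, which cancels in the end. For the upper estimate (Theorem~\ref{theo:meansquare}) we diagonalize by the characters of the class group and bound the tail of each $L$-series by its initial segment. This uses the relation $L'=(L'/L)L$ in the manner familiar from the work of Wirsing and Hal\'asz on multiplicative functions.

\subsection*{Organization of the paper}

Section~\ref{sec:regulators} states the regulator bound and proves it, first for fields whose discriminant is not too large and then for the remaining ones. The analytic estimates used there are proved in Section~\ref{sec:meansquare}, which depends only on Sections~\ref{subsec:notation} and~\ref{subsec:reminder}. Section~\ref{sec:numerics} compares the constants.

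\section{Regulators of number fields of large degree}\label{sec:regulators}

We begin with the notation (Section~\ref{subsec:notation}) and the standard facts on $L$-functions that we need (Section~\ref{subsec:reminder}).

\subsection{Notation}\label{subsec:notation}

GRH is assumed throughout. Implied constants may depend on the fixed parameters $\varepsilon$, $\eta$, $\eta_1$ and on nothing else. The symbol $o(\cdot)$ refers to $n\to\infty$ with these parameters fixed, uniformly in everything else, and $n$ is always taken sufficiently large. We put $\cL=\log D$. Minkowski's discriminant bound gives $\cL\ge n$, and hence $\zeta_K(2)\le 2^n\le D$.

Ideals are nonzero and integral, $N$ is the absolute norm, and $\Lambda$ is the von Mangoldt function on ideals. Let $\Cl$ be the ordinary class group. The \emph{twin} of $C\in\Cl$ is $C^*=[\mathfrak d]C^{-1}$, where $\mathfrak d$ is the different. We write
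\[
A(X,C)=\#\{\fa\in C: N\fa\le X\},\qquad A(X)=\sum_{C\in\Cl}A(X,C),
\]
and for $Z>0$ we let $\cG_Z=\{C\in\Cl: A(Z,C)=0\}$.

For a function $v$ on $\Cl$ and $\cB\subseteq\Cl$, put $\|v\|_\cB^2=\sum_{C\in\cB}|v(C)|^2$ and $\|v\|=\|v\|_{\Cl}$. With $\hat v(\chi)=\sum_C\chi(C)v(C)$, Parseval's identity reads $\|v\|^2=h^{-1}\sum_\chi|\hat v(\chi)|^2$. Here $\chi$ runs over the characters of $\Cl$. We set $\delta_\chi=1$ for $\chi=1$ and $\delta_\chi=0$ otherwise.

Finally, let
\[
\Gamma_K(s)=\big(\pi^{-s/2}\Gamma(s/2)\big)^{r_1}\big((2\pi)^{-s}\Gamma(s)\big)^{r_2},\qquad \psi_K=\Gamma_K'/\Gamma_K,
\]
and define
\[
m=\frac{w\sqrt D}{2^{r_1}(2\pi)^{r_2}R},\qquad
Y=\sqrt D\,e^{\psi_K(1/2)}=\frac{\sqrt D}{(8\pi e^{\gamma+\pi/2})^{r_1/2}(8\pi e^\gamma)^{r_2}}.
\]
Then
\begin{equation}\label{eq:Ym}
\frac Ym=\frac{R}{w\,\kappa_1^{r_1}\kappa_2^{r_2}}
\qquad\text{and}\qquad
\frac{\cL}{2}-3n\le\log Y\le\frac{\cL}{2}-n .
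\end{equation}

\subsection{Class group $L$-functions -- a brief reminder}\label{subsec:reminder}

The partial zeta function $\zeta(s,C)=\sum_{\fa\in C}N\fa^{-s}$ continues meromorphically to the plane and grows polynomially in vertical strips. Its only pole is simple, lies at $s=1$ and has residue $1/m$. The function $D^{s/2}\Gamma_K(s)\zeta(s,C)$ is invariant under $(s,C)\mapsto(1-s,C^*)$; see \cite[Chapter VII, \S5]{Neukirch}.

We have $\psi_K'(s)=\sum_{j\ge0}d_j(s+j)^{-2}$, where $d_j=r_1+r_2$ for even $j$ and $d_j=r_2$ for odd $j$. Thus $\psi_K$ is concave on $(0,\infty)$, $\psi_K'\le5n$ on $[\frac12,\infty)$, and for $\sigma\ge\frac14$
\[
\re\psi_K(\sigma+it)-\psi_K(\sigma)=\sum_{j\ge0}\frac{d_jt^2}{(\sigma+j)\big((\sigma+j)^2+t^2\big)}\le65nt^2 .
\]
Integrate this over $|\sigma-\frac12|\le\eta$, where $0<\eta\le\frac14$, and use concavity. The functional equation then gives
\begin{equation}\label{eq:fe}
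|\zeta(\half-\eta-it,C)|\le Y^{2\eta}e^{130\eta nt^2}\,|\zeta(\half+\eta+it,C^*)|,\qquad t\in\R .
\end{equation}

The product of the functions $L(s,\chi)=\sum_C\chi(C)\zeta(s,C)$ is the zeta function of the Hilbert class field, so each of them satisfies the Riemann hypothesis. Hence
\[
L^*(s,\chi)=\Big(\frac{s-1}{s}\Big)^{\delta_\chi}L(s,\chi)
\qquad\text{and}\qquad
a(s,\chi)=-\frac{(L^*)'(s,\chi)}{L^*(s,\chi)}
\]
are holomorphic for $\re s>\frac12$. We use three standard consequences of GRH. The first is
\begin{equation}\label{eq:crude}
|a(\sigma+it,\chi)|\ll\frac{\cL\log(3+|t|)}{\min\{1,\sigma-\frac12\}},\qquad\sigma>\half .
\end{equation}
For $\sigma\le3$ this follows from the partial fraction expansion of $L'/L$ and the bound for the number of zeros near height $t$ in \cite[Lemmas 5.4 and 5.6]{LO}; for $\sigma>3$ it is trivial. The second is
\begin{equation}\label{eq:stark}
a(\sigma,1)\le\frac2\sigma+\frac{\cL}{2}+\psi_K(\sigma),\qquad\sigma>\half .
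\end{equation}
Indeed, the difference of the two sides is the logarithmic derivative of $s(s-1)D^{s/2}\Gamma_K(s)\zeta_K(s)$ at $\sigma$. It equals the sum of $\re(\sigma-\rho)^{-1}>0$ over the nontrivial zeros $\rho$. The third is the prime ideal theorem \cite[Theorem 5.15]{IK}:
\begin{equation}\label{eq:pit}
\Psi(P,\chi):=\sum_{N\fb\le P}\Lambda(\fb)\chi(\fb)=\delta_\chi P+O\big(\sqrt P\log P\,\log(DP^n)\big),\qquad P\ge2 .
\end{equation}
The implied constants in \eqref{eq:crude} and \eqref{eq:pit} are absolute.

\subsection{The lower bound}

\begin{theo}\label{theo:main}
Assume GRH. For every $\varepsilon>0$ there is an $n_0$ such that every number field of degree $n\ge n_0$ satisfies
\[
\frac Rw\ge\big(2\pi e^{\gamma+\pi/2}\big)^{r_1/2}\big(4e^\gamma\big)^{r_2}e^{-\varepsilon n}.
\]
\end{theo}

By \eqref{eq:Ym}, the theorem says that $m\le Ye^{o(n)}$. Before proving it, we record what it means for class numbers and in which sense it is optimal.

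\begin{cor}\label{cor:sharp}
Assume GRH.
\begin{enumerate}[(a)]
\item We have $h\le e^{o(n)}\,Y\Res_{s=1}\zeta_K(s)$.
\item If a sequence of fields with $n\to\infty$ attains \eqref{eq:serre}, i.e.\ $Y=e^{o(n)}$, then along this sequence $R/w=\kappa_1^{r_1}\kappa_2^{r_2}e^{o(n)}$ and $h=e^{o(n)}$.
\end{enumerate}
\end{cor}

\begin{proof}
The residue equals $h/m=L^*(1,1)$, which gives (a). In (b) we have $\cL\ll n$. For each fixed $\sigma_0>1$, Proposition~\ref{prop:logder} below yields
\[
\log\frac hm=\int_1^{\sigma_0}a(\sigma,1)\dx\sigma+\log L^*(\sigma_0,1)\le o(n)+n\log\zeta_\Q(\sigma_0).
\]
As $\sigma_0$ is arbitrary, we obtain $1\le h\le me^{o(n)}\le Ye^{o(n)}=e^{o(n)}$. So both $h$ and $Y/m$ are $e^{o(n)}$.
\end{proof}

\subsection{Fields whose discriminant is not too large}

The next proposition is the core of the proof.

\begin{prop}\label{prop:moderate}
Fix $0<\varepsilon<1$. If $n$ is large and $\log\cL\le n^{2/3}$, then $m<Ye^{2\varepsilon n}$.
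\end{prop}

\begin{proof}
Suppose that $m\ge Ye^{2\varepsilon n}$. Note that every fixed power of $\cL$ is $e^{o(n)}$. As in Section~\ref{subsec:estimate}, put
\[
M=Ye^{\varepsilon n},\qquad E=\max_{1\le X\le M}\frac{\|A(X,\cdot)\|^2}{X}.
\]
By \eqref{eq:Msize} we have $1\le M\le\sqrt D$. Let the maximum be attained at $X_0$.

\emph{Step 1: many classes have small ideals while their twins have none.}
All values $A(X_0,C)$ are at most $X_0^2\zeta_K(2)\le D^2$. Splitting them into dyadic ranges, we find $1\le c\le D^2$ and a set $\cJ\subseteq\Cl$ with
\begin{equation}\label{eq:level}
A(X_0,C)\ge c\quad\text{for } C\in\cJ,\qquad c^2|\cJ|\gg EX_0/\cL .
\end{equation}
Put
\[
X=cM,\qquad Z=Y/c,\qquad P=X/X_0 ,
\]
so that $1\le P\le D^3$ and $0<Z\le M$. Let $\cJ_P$ consist of the classes $C[\fb]$ with $C\in\cJ$ and $N\fb\le P$. Multiplication by $\fb$ is injective on ideals, so $A(X,C)\ge c$ for all $C\in\cJ_P$.

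Proposition~\ref{prop:count}(a) gives $c|\cJ|\le A(X_0)\ll\cL hX_0/m$, and therefore $|\cJ|P\ll\cL hM/m\le\cL h$. Proposition~\ref{prop:count}(b) and \eqref{eq:level} now show that
\[
|\cJ_P|\gg\frac{|\cJ|P}{\cL^8}\gg\frac{EM}{c\,\cL^9}.
\]
By \eqref{eq:AE}, the number of classes whose twin is not in $\cG_Z$ is at most
\[
A(Z)\le EZ=e^{-\varepsilon n}EM/c,
\]
which is less than $|\cJ_P|/2$. Hence the set $\cB=\{C\in\cJ_P: C^*\in\cG_Z\}$ satisfies
\begin{equation}\label{eq:Bsize}
|\cB|\gg\frac{EM}{c\,\cL^9}.
\end{equation}

\emph{Step 2: the counting error is large on $\cB$.}
Let $\tau=\varepsilon n$ and $\eta=\varepsilon/260$, and define
\[
\phi(u)=\frac1{\sqrt{4\pi\tau}}\int_{\log u}^\infty e^{-y/2-y^2/(4\tau)}\dx y,\qquad u>0 .
\]
This function is positive and decreasing, and $\phi(1)\gg n^{-1/2}$. For $\re s>0$ its Mellin transform is $\int_0^\infty\phi(u)u^{s-1}\dx u=e^{\tau(s-1/2)^2}/s$. Mellin inversion and a shift of the contour across $s=1$ give
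\begin{equation}\label{eq:smooth}
\sum_{\fa\in C}\phi\Big(\frac{N\fa}{X}\Big)=e^{\tau/4}\frac Xm+\Delta(C),
\end{equation}
where
\[
\Delta(C)=\frac1{2\pi i}\int_{\re s=1/2-\eta}\zeta(s,C)X^se^{\tau(s-1/2)^2}\,\frac{\mathrm ds}{s}.
\]
For $C\in\cB$ the left side of \eqref{eq:smooth} is at least $c\,\phi(1)\gg c\,n^{-1/2}$, whereas $e^{\tau/4}X/m\le c\,e^{-3\varepsilon n/4}$. Thus $\Delta(C)\gg c\,n^{-1/2}$ on $\cB$. With \eqref{eq:Bsize} and $n\le\cL$ we get
\begin{equation}\label{eq:lower}
\|\Delta\|_\cB\gg\cL^{-5}\sqrt{EX}.
\end{equation}

\emph{Step 3: the counting error is small on $\cB$.}
The map $C\mapsto C^*$ sends $\cB$ injectively into $\cG_Z$, and $130\eta n=\tau/2$. By \eqref{eq:fe} and Minkowski's integral inequality,
\[
\|\Delta\|_\cB\ll X^{1/2-\eta}\,Y^{2\eta}e^{\tau\eta^2}\int_\R e^{-\tau t^2/2}\,\|\zeta(\half+\eta+it,\cdot)\|_{\cG_Z}\dx t .
\]
Since $M\le m$, Theorem~\ref{theo:meansquare} bounds the part $|t|\le\cL$ of the integral by $O(\cL^5\sqrt E\,Z^{-\eta})$.

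For $|t|>\cL$, integration of \eqref{eq:crude} from $2+it$ shows that $|L(\frac12+\eta+it,\chi)|\le\exp(O(\cL\log|t|))$. By Parseval's identity the norm in the integrand obeys the same bound. This part of the integral is therefore $O(e^{-\cL^2/4})$, which is negligible because $E\ge1$ and $Z\le D$.

Now $Y^2/(XZ)=Y/M=e^{-\tau}$, so that
\[
\|\Delta\|_\cB\ll\cL^5\sqrt{EX}\;e^{-\tau\eta(1-\eta)} .
\]
Comparison with \eqref{eq:lower} gives $e^{\varepsilon\eta(1-\eta)n}\ll\cL^{10}=e^{o(n)}$, a contradiction.
\end{proof}

\subsection{Fields with very large discriminant}

For the remaining fields we use the method of Remak \cite{Remak52} and Silverman \cite{Silverman}, together with the factorization of the regulator due to Costa and Friedman \cite{CF}. This step does not need GRH.

\begin{prop}\label{prop:large}
If $n$ is large and $\log\cL>n^{2/3}$, then one of the following holds:
\begin{enumerate}[(a)]
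\item $R\ge10^n$;
\item $r_1\le2\sqrt n$, and $K$ has a subfield $F$ of degree $n/2$ with at most $\sqrt n$ complex places whose regulator $R_F$ satisfies $R\ge n^{-3\sqrt n}R_F$.
\end{enumerate}
\end{prop}

\begin{proof}
For a unit $u$ let $\lambda(u)=([K_v:\R]\log|u|_v)_{v\mid\infty}$. By \cite{BM}, a nonzero algebraic integer of degree at most $n$ which is not a root of unity has Mahler measure at least $1+(52n\log 6n)^{-1}$. Hence
\begin{equation}\label{eq:height}
\|\lambda(u)\|_1\ge2n^{-2}\qquad\text{whenever }\lambda(u)\ne0 .
\end{equation}
Deleting one coordinate of $\lambda$ yields a lattice of covolume $R$ in $\R^r$, where $r=r_1+r_2-1$. Let $\mu_1\le\dots\le\mu_r$ be its successive minima for the maximum norm, attained at independent units $u_1,\dots,u_r$. The coordinates of $\lambda(u)$ sum to zero, so \eqref{eq:height} gives $\mu_1\ge n^{-3}$. By Minkowski's second theorem, $R\ge\mu_1\cdots\mu_r$. Put $q=\lfloor\sqrt n\rfloor$ and $F=\Q(u_1,\dots,u_{r-q})$.

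Suppose first that $F=K$. The monomials of total degree less than $n$ in $u_1,\dots,u_{r-q}$ then span $K$ over $\Q$. They are algebraic integers whose conjugates have modulus at most $\exp(n^2\mu_{r-q})$. Choosing a basis among them, we get $D\le n^n\exp(2n^3\mu_{r-q})$ from Hadamard's inequality. Hence $\mu_{r-q}\ge\cL/n^4$, and
\[
R\ge n^{-4n}\cL^{q}\ge\exp\big(qn^{2/3}-4n\log n\big)\ge10^n .
\]

Now let $F\ne K$, and let $r_F\ge r-q$ be the unit rank of $F$. Then $[F:\Q]\ge r_F+1\ge n/2-q>n/3$, so $[K:F]=2$. If $F$ has $r_2'$ complex places, then
\[
\frac{n+r_1}2=r+1\le r_F+1+q=\frac n2-r_2'+q .
\]
Thus $r_1\le2q$ and $r_2'\le q$.

Select one place of $K$ above each infinite place of $F$, and let $V$ be the set of the other $r-r_F\le q$ infinite places of $K$. On logarithmic vectors, the norm from $K$ to $F$ acts as the map $\nu$ which adds the coordinates above each place of $F$. The change of variables $x\mapsto(\nu(x),(x_v)_{v\in V})$ is unimodular. Consequently $R$ is the product of two covolumes: that of the image of the unit lattice under $\nu$, and that of its kernel, viewed in $\R^V$. The image is a sublattice of finite index in the unit lattice of $F$, so its covolume is at least $R_F$. By \eqref{eq:height}, nonzero vectors of the kernel have maximum norm at least $n^{-3}$ in $\R^V$. By Minkowski's first theorem the kernel has covolume at least $n^{-3q}$. This proves (b).
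\end{proof}

\begin{proof}[Proof of Theorem~\ref{theo:main}]
The cyclotomic field of $w$-th roots of unity has degree at least $\sqrt{w/2}$, so $w\le2n^2$. By \eqref{eq:Ym} and Propositions~\ref{prop:moderate} and~\ref{prop:large}, the bound \eqref{eq:main} holds for all fields except possibly those in case (b) of Proposition~\ref{prop:large}. In particular it holds for all fields with $r_1>2\sqrt n$.

In case (b), the subfield $F$ has at least $n/2-2\sqrt n$ real places, so \eqref{eq:main} is already known for $F$. Hence $R\ge\kappa_1^{n/2}e^{-o(n)}$. On the other hand, $w\,\kappa_1^{r_1}\kappa_2^{r_2}\le\kappa_2^{n/2}e^{o(n)}$. Since $\kappa_1>\kappa_2$, the bound holds in this case too.
\end{proof}

\section{A mean square estimate for partial zeta functions}\label{sec:meansquare}

We now prove the estimates used above. No upper bound on $D$ is assumed in this section.

\subsection{Logarithmic derivatives}

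The following bound combines Littlewood's approximation of $L'/L$ by a short sum with the argument behind \eqref{eq:serre} and its refinements in \cite{Ihara,TV}. What matters later is that the coefficient of $\log Y$ is less than $1$.

\begin{prop}\label{prop:logder}
Fix $0<\eta\le\frac14$. For $\sigma\ge\frac12+\eta$, $|t|\le\cL^3$ and all $\chi$,
\[
|a(\sigma+it,\chi)|\le2^{1/2-\sigma}\log Y+o(\cL).
\]
In particular, $\log Y\ge-o(\cL)$.
\end{prop}

\begin{proof}
For $\re s>1$ we have
\[
a(s,\chi)=\sum_\fa\Lambda(\fa)\chi(\fa)N\fa^{-s}-\delta_\chi\int_1^\infty\Big(1-\frac1x\Big)x^{-s}\dx x .
\]
Let $s=\sigma+it$ be as in the statement. The integral
\[
\frac1{2\pi i}\int_{\re u=1}a(s+u,\chi)\Gamma(u)\cL^u\dx u
\]
equals the preceding expression with the weights $e^{-N\fa/\cL}$ and $e^{-x/\cL}$ inserted. Shift the contour to $\re u=-\eta/2$ and apply \eqref{eq:crude} there. This gives
\begin{equation}\label{eq:short}
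a(s,\chi)=\sum_\fa\Lambda(\fa)\chi(\fa)N\fa^{-s}e^{-N\fa/\cL}+O\big(\cL^{1/2}+\cL^{1-\eta/2}\log\cL\big).
\end{equation}
Hence $|a(s,\chi)|\le\Sigma(\sigma)+o(\cL)$, where $\Sigma(\sigma)=\sum_\fa\Lambda(\fa)N\fa^{-\sigma}e^{-N\fa/\cL}$.

Fix $0<\eta_1<\eta$. By \eqref{eq:short} with $\eta_1$ in place of $\eta$, by \eqref{eq:stark}, and since $\psi_K'\le5n$,
\[
\Sigma(\half+\eta_1)=a(\half+\eta_1,1)+o(\cL)\le\log Y+5\eta_1n+o(\cL).
\]
Only ideals with $N\fa\ge2$ contribute to $\Sigma$, and $|\log Y|\le3\cL$. Therefore
\[
\Sigma(\sigma)\le2^{1/2+\eta_1-\sigma}\,\Sigma(\half+\eta_1)\le2^{1/2-\sigma}\log Y+8\eta_1\cL+o(\cL).
\]
As $\eta_1$ is arbitrary, the first claim follows. The second is obtained by taking $\sigma=1$.
\end{proof}

\subsection{Counting ideals and ideal classes}

Part (b) below is the expansion argument of \cite{JMV} in the form that we need.

\begin{prop}\label{prop:count}
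\begin{enumerate}[(a)]
\item For $1\le X\le D$ we have $A(X)\ll\cL hX/m$.
\item Let $\cJ\subseteq\Cl$ and $1\le P\le D^3$. The set $\cJ_P=\{C[\fb]: C\in\cJ,\ N\fb\le P\}$ satisfies
\[
|\cJ_P|\gg\min\big\{h,\ |\cJ|P/\cL^8\big\}.
\]
\end{enumerate}
\end{prop}

\begin{proof}
(a) Let $\sigma=1+1/\cL$. By \eqref{eq:crude}, $L^*(\sigma,1)\ll L^*(1,1)=h/m$. Hence $A(X)\le X^\sigma\zeta_K(\sigma)\ll X\cL h/m$.

(b) Since $\cJ\subseteq\cJ_P$, we may assume that $P>\cL^8$ and $\cJ\neq\emptyset$. The error term in \eqref{eq:pit} is $O(\sqrt P\cL^3)$, so $\Psi(P,1)\ge P/2$. The function
\[
v(C)=\frac1{\Psi(P,1)}\sum_{N\fb\le P}\Lambda(\fb)\,\mathbf 1_\cJ\big(C[\fb]^{-1}\big)
\]
is supported in $\cJ_P$, has sum $|\cJ|$, and satisfies $\hat v(\chi)=\hat{\mathbf 1}_\cJ(\chi)\Psi(P,\chi)/\Psi(P,1)$. The Cauchy--Schwarz inequality and Parseval's identity give
\[
|\cJ|^2\le|\cJ_P|\,\|v\|^2\ll|\cJ_P|\Big(\frac{|\cJ|^2}{h}+\frac{\cL^6|\cJ|}{P}\Big). \qedhere
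\]
\end{proof}

\subsection{Tails of power series}

For $f(z)=\sum_kb_kz^k$ put $\|f\|_\varrho^2=\sum_k|b_k|^2\varrho^{2k}$, the mean of $|f|^2$ on $|z|=\varrho$.

\begin{prop}\label{prop:tail}
Let $f$ and $g$ be holomorphic in the unit disc with $zf'=gf$. Write $f=H+G$, where $H$ collects the terms of degree less than $k_0\ge1$. Let $0<\varrho<\varrho_0<1$ and $\theta<1$. If $|g|\le\theta k_0$ on $|z|=\varrho$ and $|g|\le Bk_0$ on $|z|=\varrho_0$, then
\[
|G(z)|\le\frac{B}{(1-\theta)\sqrt{\varrho-|z|}}\Big(\frac{|z|}{\varrho_0}\Big)^{k_0}\|H\|_{\varrho_0}\qquad\text{for }|z|<\varrho .
\]
\end{prop}

\begin{proof}
Let $\Pi$ delete the terms of degree less than $k_0$. Applying $\Pi$ to the differential equation gives $zG'=gG+\Pi(gH)$. Hence
\[
k_0\|G\|_\varrho\le\|zG'\|_\varrho\le\theta k_0\|G\|_\varrho+(\varrho/\varrho_0)^{k_0}Bk_0\|H\|_{\varrho_0}.
\]
This bounds $\|G\|_\varrho$. By the Cauchy--Schwarz inequality,
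\[
|G(z)|\le\|G\|_\varrho\,(|z|/\varrho)^{k_0}\big(1-|z/\varrho|^2\big)^{-1/2},
\]
and it remains to note that $1-|z/\varrho|^2\ge\varrho-|z|$.
\end{proof}

\subsection{Classes without ideals of small norm}\label{subsec:estimate}

Fix $0<\varepsilon<1$ and put $M=Ye^{\varepsilon n}$. Then
\begin{equation}\label{eq:Msize}
\varepsilon\cL/24\le\log M\le\cL/2 .
\end{equation}
The upper bound follows from \eqref{eq:Ym}, and so does the lower bound if $\cL\ge12n$. If $\cL<12n$, then Proposition~\ref{prop:logder} gives $\log M\ge\varepsilon n/2$, which suffices. Define
\[
E=\max_{1\le X\le M}\frac{\|A(X,\cdot)\|^2}{X}.
\]
The maximum is attained at an integer, and $E\ge1$. Since the numbers $A(X,C)$ are integers,
\begin{equation}\label{eq:AE}
A(X)\le\|A(X,\cdot)\|^2\le EX,\qquad0<X\le M .
\end{equation}

\begin{theo}\label{theo:meansquare}
Fix $0<\eta\le\frac14$ and assume that $M\le m$. For $0<Z\le M$ and $|t|\le\cL$,
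\[
\|\zeta(\half+\eta+it,\cdot)\|_{\cG_Z}\ll\cL^5\sqrt E\,Z^{-\eta}.
\]
\end{theo}

\begin{proof}
Put $T=\cL^3$ and $k_0=\lceil T(\log M-1)\rceil$, and substitute
\[
s=\half+T(1-z),\qquad|z|<1 .
\]
On the circle $|z|=1-\alpha/T$ we have $\re s\ge\frac12+\alpha$ and $|\im s|\le T$.

Let $\cP$ be the orthogonal projection onto the constant functions on $\Cl$, and define
\[
f(z,\cdot)=\zeta(s,\cdot)-s^{-1}\cP\zeta(s,\cdot).
\]
Then $\hat f(z,\chi)=L^*(s,\chi)$ for every $\chi$, so $f$ is holomorphic in the unit disc. Conversely,
\begin{equation}\label{eq:recover}
\zeta(s,\cdot)=f(z,\cdot)+(s-1)^{-1}\cP f(z,\cdot).
\end{equation}
Write $f=H+G$, where $H$ collects the terms of degree less than $k_0$ in $z$.

\emph{Step 1: the initial segment.}
With the Poisson weights $p_k(y)=e^{-y}y^k/k!$ we have
\[
N\fa^{-s}=N\fa^{-1/2}\sum_{k\ge0}p_k(T\log N\fa)\,z^k .
\]
The Taylor coefficients of $1/s=(T+\frac12-Tz)^{-1}$ are positive and sum to $2$. Let $|z|=1-\alpha/T$ with $0<\alpha\le\frac14$. Computing the coefficients of $f$ near $z=0$, where the Dirichlet series converge absolutely, we obtain
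\begin{equation}\label{eq:major}
|H(z,\cdot)|\le S+2\cP S,\qquad
S(C):=\sum_{\fa\in C}N\fa^{-1/2}\sum_{k<k_0}p_k(T\log N\fa)|z|^k .
\end{equation}

The inner sum in $S$ is at most $N\fa^{-\alpha}$. With $x=1-4\cL/T$ it is also at most
\[
x^{-k_0}\sum_{k\ge0}p_k(T\log N\fa)x^k=x^{-k_0}N\fa^{-4\cL}\ll\Big(\frac{M}{e\,N\fa}\Big)^{4\cL},
\]
because $k_0(\cL/T)^2\ll1$. Hence the ideals with $N\fa>M$ contribute only $O(D^{-4}M^2\zeta_K(2))=O(D^{-2})$ to $\sum_CS(C)$.

Split the other ideals into the $O(\cL)$ ranges $X_j/2<N\fa\le X_j$, where $X_j=2^{-j}M\ge1$. In a class of $\cG_Z$, every ideal has $N\fa^{-\alpha}\le Z^{-\alpha}$. So \eqref{eq:AE} gives
\begin{equation}\label{eq:S}
\|S\|_{\cG_Z}\ll Z^{-\alpha}\sum_jX_j^{-1/2}\|A(X_j,\cdot)\|+D^{-2}\ll\cL\sqrt E\,Z^{-\alpha}.
\end{equation}
The geometric mean of \eqref{eq:AE} and Proposition~\ref{prop:count}(a) is the bound $A(X_j)\ll X_j\sqrt{E\cL h/m}$. Since $M\le m$, it follows that
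\begin{equation}\label{eq:PS}
\|\cP S\|\ll h^{-1/2}\sum_jX_j^{-1/2-\alpha}A(X_j)+D^{-2}\ll\sqrt{\cL E}\,M^{-\alpha}.
\end{equation}

Put $\varrho_0=1-1/(T\cL)$. We apply \eqref{eq:major}--\eqref{eq:PS} with $\alpha=1/\cL$ and with $\frac12$ in place of $Z$, noting that $\cG_{1/2}=\Cl$. This shows that $\|H(z,\cdot)\|\ll\cL\sqrt E$ on $|z|=\varrho_0$. By Parseval's identity,
\begin{equation}\label{eq:H}
\frac1h\sum_\chi\|\hat H(\cdot,\chi)\|_{\varrho_0}^2\ll\cL^2E .
\end{equation}

\emph{Step 2: the tail.}
For each $\chi$, the function $\hat f(\cdot,\chi)$ solves $z\hat f'=g\hat f$ with $g(z)=Tz\,a(s,\chi)$. Put $\varrho=1-\eta/(2T)$. On $|z|=\varrho$, Proposition~\ref{prop:logder}, the inequality $Y\le M$ and \eqref{eq:Msize} give
\[
|g|\le T\big(2^{-\eta/2}\log M+o(\cL)\big)\le2^{-\eta/4}k_0 .
\]
On $|z|=\varrho_0$, \eqref{eq:crude} and \eqref{eq:Msize} give $|g|\ll T\cL^3\ll\cL^2k_0$.

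Now let $s=\frac12+\eta+it$ with $|t|\le\cL$, i.e.\ $z=1-(\eta+it)/T$. Then $|z|=1-\alpha/T$ with
\begin{equation}\label{eq:alpha}
\eta-1/\cL\le\alpha\le\eta .
\end{equation}
We have $\varrho-|z|\ge\eta/(4T)$, $\varrho_0^{-k_0}\ll1$ and $|z|^{k_0}\ll M^{-\alpha}$. Proposition~\ref{prop:tail} therefore yields
\[
|\hat G(z,\chi)|\ll\cL^2\sqrt T\,M^{-\alpha}\|\hat H(\cdot,\chi)\|_{\varrho_0}.
\]
Squaring, averaging over $\chi$ and using \eqref{eq:H}, we obtain
\begin{equation}\label{eq:G}
\|G(z,\cdot)\|\ll\cL^5\sqrt E\,M^{-\alpha}.
\end{equation}

\emph{Step 3: conclusion.}
At this point $s$ we have $|s-1|\ge\frac14$. By \eqref{eq:recover} and \eqref{eq:major}, and then by \eqref{eq:S}, \eqref{eq:PS}, \eqref{eq:G} and $Z\le M$,
\[
\|\zeta(s,\cdot)\|_{\cG_Z}\ll\|S\|_{\cG_Z}+\|\cP S\|+\|G(z,\cdot)\|\ll\cL^5\sqrt E\,Z^{-\alpha}.
\]
Finally, \eqref{eq:alpha} and $Z\le D$ give $Z^{-\alpha}\le eZ^{-\eta}$.
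\end{proof}

\section{Numerical comparison}\label{sec:numerics}

Table~\ref{tab:constants} lists the constants in bounds of the form $R/w\ge c_1^{r_1}c_2^{r_2}e^{-o(n)}$. Its last two columns show the root discriminants, for totally real and totally complex fields, to which these constants correspond under \eqref{eq:cnf} when $h$ and the residue are $e^{o(n)}$. The comparison is asymptotic: we have not made $n_0$ explicit, and Theorem~\ref{theo:main} says nothing about small degrees.

\begin{table}[h]
\centering\small
\begin{tabular}{@{}llcccc@{}}\toprule
 & assumptions & $c_1$ & $c_2$ & $4c_1^2$ & $2\pi c_2$\\ \midrule
Zimmert \cite{Zimmert} & none & 3.562 & 3.172 & 50.7 & 19.9\\
Tsfasman--Vl\u{a}du\c{t} \cite{TV} & GRH, $D^{1/n}$ bounded & 3.899 & 3.562 & 60.8 & 22.3\\
Theorem~\ref{theo:main} & GRH & 7.337 & 7.124 & 215.3 & 44.7\\ \bottomrule
\end{tabular}
\caption{Asymptotic lower bounds for $R/w$ (decimals truncated).}
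\label{tab:constants}
\end{table}

\end{document}
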